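\documentclass[11pt]{amsart}
\usepackage[a4paper,margin=3cm]{geometry}
\usepackage{amssymb}
\usepackage[authoryear,round]{natbib}
\usepackage[colorlinks,allcolors=blue]{hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{assumption}{Assumption}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]
\newcommand{\md}{\,\mathrm{d}}
\newcommand{\me}{\mathrm{e}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\sF}{\mathsf{F}}
\newcommand{\bn}{\mathbf{n}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\nm}[1]{[\![#1]\!]}

\begin{document}
\title{Sequential propagation of chaos for point charges}
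\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{propagation of chaos, sequential interaction, singular force, Vlasov--Poisson equation, Vlasov--Maxwell system, Coulomb logarithm}

\begin{abstract}
\noindent
Second-order particle systems with sequential interaction are shown to converge to the Vlasov equation for forces with an arbitrary integrable singularity at the origin. The force is not regularized, no noise is needed, and chaos holds in total variation. For the exact Coulomb or Newton force in three dimensions, the $n$-th particle approximates the Vlasov--Poisson dynamics on every bounded time interval at the rate $\sqrt{\log n/n}$. This rate is optimal: on an initial time interval the rescaled error satisfies a central limit theorem governed by Landau's diffusion matrix. The relativistic Vlasov--Maxwell system is also obtained as a sequential limit of point charges with their exact retarded fields, subject only to a bound on the momenta that may tend to infinity.
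\end{abstract}

\maketitle

\section{Introduction}

This paper concerns point particles that interact through a singular force and are generated one at a time, each feeling only those generated before it. The $n$-th particle $Z^n=(X^n,V^n)$ moves in $\R^d\times\R^d$, $d\ge2$, according to
\begin{equation}\label{eq:seq}
\left\{\begin{aligned}
\md X^n_t&=V^n_t\md t,\qquad \md V^n_t=(K*\mu^{n-1}_t)(X^n_t)\md t+\sigma\md W^n_t,\\
\mu^n_t&=\mu^{n-1}_t+\alpha_n(\delta_{Z^n_t}-\mu^{n-1}_t),\qquad \mu^0_t=0.
\end{aligned}\right.
\end{equation}
The update rates satisfy $\alpha_1=1$ and $\alpha_n\in(0,1)$ for $n\ge2$. The initial states $Z_0^n$, which have a common density $f_0$, and the Brownian motions $W^n$ are all independent. The convolution acts on positions, and $\sigma\ge0$. Our main interest is in $\sigma=0$.

The expected limit of \eqref{eq:seq} is the Vlasov equation
\begin{equation}\label{eq:vlasov}
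\partial_tf+v\cdot\nabla_xf+F\cdot\nabla_vf=\frac{\sigma^2}{2}\Delta_vf,\qquad F=K*\rho,\quad\rho=\int f\md v,
\end{equation}
which is also the expected limit of the symmetric system
\begin{equation}\label{eq:sym}
\md X^{n,N}_t=V^{n,N}_t\md t,\qquad \md V^{n,N}_t=\frac1N\sum_{i\le N,\,i\ne n}K(X^{n,N}_t-X^{i,N}_t)\md t+\sigma\md W^n_t.
\end{equation}

Sequential interaction was introduced by \citet{DJL} to obtain a particle method that can be refined without recomputing the existing particles. They proved sequential propagation of chaos (SPoC) under monotonicity conditions. \citet{WZa} obtained sharp incremental entropy bounds for bounded kernels and non-degenerate noise, and \citet{WZb} studied the fluctuations. These results leave out the forces of plasma physics and stellar dynamics, two of the principal uses of particle methods.

For the symmetric system, singular forces are a long-standing problem. The Lipschitz case is due to \citet{BH} and \citet{Dob}. \citet{HJ} treated $|K(x)|\sim|x|^{-\lambda}$ with $\lambda<1$, \citet{BDJ} treated $K\in L^2_{\rm loc}$, and \citet{DJ} reached $L^{2-\eta}_{\rm loc}$ for a small $\eta>0$. With a vanishing noise, \citet{NN} allow $\lambda<(d+1)/2$. The three-dimensional Coulomb force, $\lambda=2$, lies outside all these ranges. It has been handled with an $N$-dependent cutoff, see \citet{LP}, and, in the repulsive case, with fixed noise for a short time by \citet{FW}. For the Vlasov--Maxwell system, the derivations of \citet{Gol} and \citet{Laz} start from smeared charges.

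We show that the sequential system converges without these restrictions. Theorem~\ref{thm:L1} gives SPoC in total variation for every integrable singularity, so for all $\lambda<d$. Theorem~\ref{thm:VP} determines the exact rate for three-dimensional Coulomb and Newton particles, and identifies the error as a Landau diffusion. Theorem~\ref{thm:VM} derives the Vlasov--Maxwell system from point charges. To our knowledge these are the first convergence results for the three-dimensional Vlasov--Poisson and Vlasov--Maxwell systems with general smooth data in which the particles are noiseless and their fields are not regularized. They concern the sequential dynamics, and do not settle the corresponding problem for \eqref{eq:sym}.

The proofs start from one observation. Given its predecessors, a particle of \eqref{eq:seq} is a test particle in a prescribed field. Its flow therefore preserves Lebesgue measure on the \emph{one-particle} phase space, however singular the field is. This controls close encounters, and it yields an $L^1$ stability estimate in which the force is never differentiated. As in \citet{WZa}, we then split the empirical field into a martingale and an average of conditional expectations.

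The sharp Coulomb rate needs more. The field error at a fixed time has size $n^{-1/3}$, and becomes smaller only when integrated along a trajectory that itself depends on the field. We capture this gain by a dyadic sewing argument in $L^1$ of phase space. It combines ideas from \citet{Gub} and \citet{CG} with the maximal function technique of \citet{CDL}; see also \citet{CJ} for second-order flows.

Section~\ref{sec:2} states the results and Section~\ref{sec:3} contains auxiliary lemmas. The three theorems are proved in Sections~\ref{sec:4}, \ref{sec:5} and~\ref{sec:6}. Appendix~\ref{app} proves global existence of the particle trajectories for Riesz forces in three dimensions.

\smallskip
We use the following notation. The $\sigma$-field $\cF_n$ is generated by $(Z^i_0,W^i)_{i\le n}$, and $\E_n=\E[\,\cdot\,|\cF_n]$. The total variation norm $\|\cdot\|$ is normalized to equal the $L^1$ norm on densities. Lebesgue measure is written $|\cdot|$. Constants $C$ may depend on the kernel, on $\sigma$, on the time horizon $T$ and on the limiting solution, but never on $n$.

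\section{Main results}\label{sec:2}

Put $w_{n,i}=\alpha_i\prod_{j=i+1}^n(1-\alpha_j)$, so that $\sum_{i\le n}w_{n,i}=1$, and
\[
\cK_n(x_i)=\sum_{i=1}^nw_{n,i}x_i,\qquad\theta_n=\sum_{i=1}^nw_{n,i}^2 .
\]
Thus $\mu^n_t=\cK_n(\delta_{Z^i_t})$. For $\alpha_n=1/n$ we have $w_{n,i}=\theta_n=1/n$. We measure the error by
\[
e_n(t)=\E\|\nu^n_t-f_t\|,\qquad\nu^n_t=\mathrm{Law}(Z^n_t\,|\,\cF_{n-1}).
\]

For a general kernel, a velocity may blow up in finite time. We therefore fix \emph{speed limits} $R_n\in[1,\infty]$, put $\zeta_n=\inf\{t\ge0:|V^n_t|\ge R_n\}$, and keep $V^n$ constant after $\zeta_n$. The particle continues to move and to act on its successors. The choice $R_n=\infty$ is \eqref{eq:seq} itself.

\subsection{SPoC for integrable forces}

\begin{assumption}[integrability]\label{as:K}
$K$ is locally Lipschitz on $\R^d\setminus\{0\}$ and belongs to $L^1(\R^d)+L^\infty(\R^d)$.
\end{assumption}

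No sign, symmetry or potential structure is assumed, nor any bound on $\nabla K$ near the origin.

\begin{assumption}[regular limit]\label{as:f}
$(f_t)_{t\le T}$ is a bounded solution of \eqref{eq:vlasov} consisting of probability densities. It is of class $C^1$, and $C^2$ in $v$ if $\sigma>0$. With $\psi_t=\int|\nabla_vf_t|\md v$,
\[
\sup_{t\le T}\Big(\|\rho_t\|_{L^\infty}+\|\psi_t\|_{L^1}+\|\psi_t\|_{L^\infty}+\int|v|f_t\md z\Big)<\infty .
\]
\end{assumption}

For $\sigma=0$ this holds for every compactly supported $C^1$ solution of mass one. Define
\[
\omega(\theta)=\inf\big\{\|K_1\|_{L^1}+\theta^{1/2}(1+\|K_2\|_{L^2}+\|K_3\|_{L^\infty}):K=K_1+K_2+K_3\big\}.
\]
Taking $K_1=K\one_{\{|K|>m\}}$ with $m$ large shows that $\omega(\theta)\to0$ as $\theta\to0$.

\begin{thm}\label{thm:L1}
Let Assumptions \ref{as:K} and \ref{as:f} hold, and let $n\le R_n<\infty$. Then the sequential system almost surely has a unique solution on $[0,T]$, and
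\begin{enumerate}
\item if $\alpha_n\to0$ and $\sum\alpha_n=\infty$, then $\sup_{t\le T}e_n(t)\to0$;
\item if $\alpha_n=1/n$, then $\sup_{t\le T}e_n(t)\le C\omega(1/n)$.
\end{enumerate}
The constant does not depend on $(R_n)$. If $d=3$, $\sigma=0$ and $K(x)=\pm x/|x|^{\lambda+1}$ with $1<\lambda<3$, the same statements hold with $R_n=\infty$.
\end{thm}

\begin{rem}
If $K\in L^p+L^\infty$ with $1<p\le2$, truncation at height $n^{1/p}$ gives $\omega(1/n)\le Cn^{-(1-1/p)}$. If $|K(x)|\le C|x|^{-\lambda}$ with $d/2<\lambda<d$, splitting at radius $n^{-1/d}$ gives $\omega(1/n)\le Cn^{-(1-\lambda/d)}$.
\end{rem}

\begin{rem}
Bounds on $e_n$ imply the usual forms of chaos. Successive conditioning gives, for any $n_1<\dots<n_k$,
\[
\|\mathrm{Law}(Z^{n_1}_t,\dots,Z^{n_k}_t)-f_t^{\otimes k}\|\le e_{n_1}(t)+\dots+e_{n_k}(t).
\]
For measurable $\varphi$ with $|\varphi|\le1$, orthogonality of martingale differences gives
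\[
\E|\langle\mu^n_t-f_t,\varphi\rangle|\le\theta_n^{1/2}+\cK_n(e_i(t)).
\]
Suppose $\alpha_n=1/n$ and $\sum e_n(t)/n<\infty$, as for all the power rates in this paper. Then Kronecker's lemma and the strong law for martingales show that $\mu^n_t\to f_t$ weakly, almost surely.
\end{rem}

\subsection{The sharp rate for Vlasov--Poisson}

Let $d=3$, $\sigma=0$ and $K(x)=\pm x/|x|^3$, and let $f_0\in C^1_c(\R^6)$ be a probability density. By \citet{Pfa} and \citet{Sch}, equation \eqref{eq:vlasov} has a global $C^1$ solution, with compact support on bounded time intervals. Let $\Phi_{s,t}$ be its characteristic flow and $\bar Z^n_t=\Phi_{0,t}(Z^n_0)$. Fix any $T>0$ and put
\[
\delta_n=\sqrt{\frac{\log(n+1)}{n}},\qquad\tau=T\wedge\|\nabla F\|_{L^\infty([0,T]\times\R^3)}^{-1/2}.
\]
Let $\Pi_w$ be the orthogonal projection onto $w^\perp$, and define Landau's matrix
\[
A(t,x,v)=2\pi\int_{\R^3}\frac{\Pi_{v-v'}}{|v-v'|}\,f_t(x,v')\md v'.
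\]
With the $6\times3$ matrix $J_{u,t}(z)=(\nabla_v\Phi_{u,t})(\Phi_{0,u}z)$, set
\[
\Sigma_t(z)=\int_0^tJ_{u,t}(z)\,A(u,\Phi_{0,u}z)\,J_{u,t}(z)^{\intercal}\md u .
\]

\begin{thm}\label{thm:VP}
In this setting let $\alpha_n=1/n$ and $R_n=\infty$.
\begin{enumerate}
\item For all $n\ge1$,
\[
\sup_{t\le T}\Big(e_n(t)+\E\big[|Z^n_t-\bar Z^n_t|\wedge1\big]\Big)\le C\delta_n .
\]
\item For $0<t\le\tau$, the pair $\big(Z_0^n,\delta_n^{-1}(Z^n_t-\bar Z^n_t)\big)$ converges in law to $(z,\xi)$, where $z$ has density $f_0$ and, given $z$, $\xi$ has law $\mathcal N(0,\Sigma_t(z))$.
\item For $0<t\le\tau$, both $e_n(t)/\delta_n$ and $\E[|Z^n_t-\bar Z^n_t|\wedge1]/\delta_n$ have a positive lower limit. Hence the rate in (1) is optimal for every $f_0$ and every $T$.
\end{enumerate}
\end{thm}

\begin{rem}
The limit $\xi$ solves the linearized characteristic equation with the random force $A^{1/2}\md W$. Each dyadic range of impact parameters between $n^{-1/2}$ and $1$ contributes equally to the variance, which produces the Coulomb logarithm. Landau diffusion of a tagged particle in other models and regimes is studied by \citet{DGL}, \citet{NVW} and \citet{BL}. The restriction $t\le\tau$ prevents two characteristics from meeting twice. We do not identify the limit law at later times.
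\end{rem}

\subsection{SPoC for Vlasov--Maxwell}

Now $v\in\R^3$ is a momentum, $\hat v=v/\sqrt{1+|v|^2}$, and $\sF=(E,B)$ is an electromagnetic field with Lorentz force $\mathsf L(v)\sF=E+\hat v\times B$. The limiting system is
\begin{equation}\label{eq:VM}
\left\{\begin{aligned}
&\partial_tf+\hat v\cdot\nabla_xf+\mathsf L(v)\sF\cdot\nabla_vf=0,\\
&\partial_tE=\nabla\times B-4\pi\textstyle\int\hat vf\md v,\qquad\partial_tB=-\nabla\times E,\\
&\nabla\cdot E=4\pi\textstyle\int f\md v,\qquad\nabla\cdot B=0 .
\end{aligned}\right.
\end{equation}

\begin{assumption}[classical solution]\label{as:VM}
$(f,\sF)$ is a $C^1$ solution of \eqref{eq:VM} on $[0,T]$ with $C^\infty$ initial data, $f_0$ is a probability density, and $f$ has compact support, on which $|v|\le P$.
\end{assumption}

Let $Z=(X,V)$ be a path with $V$ Lipschitz and $\dot X=\hat V$, extended to negative times by uniform motion. Its Li\'enard--Wiechert field $\sF[Z]=(E,B)$ is given by
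\begin{equation}\label{eq:LW}
E(t,x)=\frac{(1-|\dot X_s|^2)(\bn-\dot X_s)}{(1-\bn\cdot\dot X_s)^3|y|^2}+\frac{\bn\times((\bn-\dot X_s)\times\ddot X_s)}{(1-\bn\cdot\dot X_s)^3|y|},\qquad B=\bn\times E .
\end{equation}
Here the retarded time $s$ is defined by $t-s=|x-X_s|$, and $y=x-X_s$, $\bn=y/|y|$. This field solves Maxwell's equations in distributions for a unit point charge on the path; see \citet{Spo}.

Let $\bar Z$ be a characteristic of \eqref{eq:VM} with initial density $f_0$. Let $\sF^{\rm in}$ be the vacuum solution with data $\sF(0,\cdot)-\E\,\sF[\bar Z](0,\cdot)$. These data are smooth and divergence free, and they depend only on the initial data of \eqref{eq:VM}. With $\alpha_n=1/n$ and $\sF^0=\sF^{\rm in}$, the sequential system is
\begin{equation}\label{eq:seqVM}
\dot X^n_t=\hat V^n_t,\qquad\dot V^n_t=\one_{\{t<\zeta_n\}}\mathsf L(V^n_t)\sF^{n-1}(t,X^n_t),\qquad\sF^n=\sF^{\rm in}+\frac1n\sum_{i=1}^n\sF[Z^i].
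\end{equation}
Thus $\sF^n$ solves Maxwell's equations with the point sources $\mu^n$.

\begin{thm}\label{thm:VM}
Let Assumption \ref{as:VM} hold. Let $(R_n)$ be nondecreasing, with $\lim R_n>P$ and $R_n=O(\log\log n)$. Then \eqref{eq:seqVM} almost surely has a unique solution on $[0,T]$. For every $\gamma<1/3$ and every ball $Q\subset\R^3$ there is $C$ such that
\[
\sup_{t\le T}e_n(t)+\bP(\zeta_n\le T)+\E\int_0^T\!\!\int_Q|\sF^n-\sF|\md x\md t\le Cn^{-\gamma}.
\]
\end{thm}

\begin{rem}
If $R_n\to\infty$, one and the same particle system converges on every interval on which Assumption~\ref{as:VM} holds. We do not know whether the speed limit can be removed altogether. For smooth admissible data, classical solutions persist as long as the momenta stay bounded \citep{GS}, and the preprint \citet{OAI} asserts that they are global. Neither fact is used below.
\end{rem}

\section{Auxiliary lemmas}\label{sec:3}

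\subsection{A recursive Gronwall inequality}

\begin{lem}\label{lem:rec}
Let $\Lambda,\eps_n\ge0$, and let $x_n:[0,T]\to[0,\infty]$ be measurable, with $x_1\le\eps_1$ and
\[
x_{n+1}(t)\le\eps_{n+1}+\Lambda\int_0^t\cK_n(x_i(s))\md s .
\]
\begin{enumerate}
\item We have $x_n(t)\le\me^{\Lambda t}\max_{i\le n}\eps_i$.
\item If $\eps_n\to0$ and $\sum\alpha_n=\infty$, then $\sup_tx_n(t)\to0$.
\item If $\alpha_n=1/n$ and $\eps_n\le\eps(N/n)^{1/2}$ for $n\le N$, then $x_n(t)\le\eps(N/n)^{1/2}\me^{3\Lambda t}$ for $n\le N$.
\end{enumerate}
The bounds on $x_n$ in (1) and (3) use the hypothesis only for $x_1,\dots,x_n$.
\end{lem}

\begin{proof}
Claims (1) and (3) follow by induction, the latter because $n^{-1}\sum_{i\le n}i^{-1/2}\le3(n+1)^{-1/2}$. For (2), let $x(t)=\limsup_n\sup_{s\le t}x_n(s)$, which is bounded by (1). Since $w_{n,i}\to0$ for each $i$, Fatou's lemma gives $x(t)\le\Lambda\int_0^tx(s)\md s$. Hence $x=0$.
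\end{proof}

\subsection{A test particle among moving singularities}

Let $Y^1,\dots,Y^m$ be deterministic Lipschitz curves in $\R^d$, let $K$ satisfy Assumption~\ref{as:K}, and let $G(t,x)=\sum_ic_iK(x-Y^i_t)$ with $c_i>0$. For $R<\infty$ consider
\begin{equation}\label{eq:test}
\md X_t=V_t\md t,\qquad\md V_t=G(t,X_t)\md t+\sigma\md W_t
\end{equation}
in the set $U=\{(t,x,v):|v|<R,\ x\ne Y^i_t\text{ for all }i\}$. Let $\zeta$ be the first time at which $|V_t|\ge R$, and put
\[
\cA=\partial_t+v\cdot\nabla_x+G\cdot\nabla_v-\tfrac{\sigma^2}2\Delta_v .
\]

\begin{lem}\label{lem:test}
Let $Z_0$ be independent of $W$ and have a bounded density $f_0$. Almost surely, \eqref{eq:test} has a unique solution up to $\zeta\wedge T$, which stays at a positive distance from the curves. The measure $\bP(Z_t\in\cdot\,,\,t<\zeta)$ has a density $g_t\le\|f_0\|_{L^\infty}\one_{\{|v|<R\}}$. If $\varphi$ is bounded, of class $C^1$ (and $C^2$ in $v$ if $\sigma>0$), and vanishes for $|v|\ge R$, then
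\begin{equation}\label{eq:stab}
\|g_t-\varphi_t\|\le\|f_0-\varphi_0\|+\int_0^t\!\!\int|\cA\varphi|\md z\md s .
\end{equation}
\end{lem}

\begin{proof}
Fix the Brownian path. In the variables $(x,v-\sigma W_t)$, equation \eqref{eq:test} is an ODE with a locally Lipschitz, divergence-free field. Let $\Psi_{s,t}$ be the solution map, defined at the points whose trajectory stays in $U$ between the times $s$ and $t$. It preserves Lebesgue measure, and its inverse is $\Psi_{t,s}$.

Collisions are excluded by a classical argument, cf.\ \citet{Aiz}. For a bounded set $B$ of starting points,
\[
\int_B\int_0^T\frac{\one_{\{\Psi_{0,t}z\text{ is defined}\}}}{|X_t-Y^i_t|}\md t\md z\le\int_0^T\!\!\int_{|x|\le C,\,|v|<R}\frac{\md z\md t}{|x-Y^i_t|}<\infty,
\]
since $d\ge2$. The derivative of $\log|X_t-Y^i_t|$ is bounded by $C/|X_t-Y^i_t|$. So almost every trajectory stays away from the curves and can leave $U$ only through $|v|=R$. The same holds backward from any fixed time.

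Measure preservation gives $g_t(z)=\E[f_0(\Psi_{t,0}z)]$, where the integrand is zero if $\Psi_{t,0}z$ is undefined. This proves the bound on $g_t$. The process $\check Z_s=\Psi_{t,t-s}z$ solves an SDE with the reversed drift, driven by the Brownian motion $W_{t-s}-W_t$. By It\^o's formula,
\[
\varphi(t-s,\check Z_s)+\int_0^s\cA\varphi(t-u,\check Z_u)\md u
\]
is a local martingale up to the exit from $U$. For almost every $z$, the function $\varphi$ vanishes at the exit point. By localization and dominated convergence, with the same convention on undefined terms,
\[
\big|\varphi_t(z)-\E[\varphi_0(\Psi_{t,0}z)]\big|\le\E\int_0^t|\cA\varphi|(s,\Psi_{t,s}z)\md s .
\]
Integrating in $z$ and using measure preservation again gives \eqref{eq:stab}.
\end{proof}

\subsection{The time spent near a curve}

We use the setting of Theorem~\ref{thm:VP} and write $\Phi_{s,u}=(\bar X_{s,u},\bar V_{s,u})$. Let $\cR_n$ be the set of numbers $2^{-j}$, $j\ge0$, that lie in $[n^{-1/2},1]$. For an \emph{arbitrary} measurable curve $Y$, an interval $I=[s,s+h]\subset[0,T]$ and $r\le1$, put
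\[
N_r(z)=r^{-2}\int_I\one_{\{|\bar X_{s,u}z-Y_u|\le r\}}\md u .
\]
The next lemma is a form of velocity averaging \citep{GLPS}. A related two-time estimate appears in \citet{NN}.

\begin{lem}\label{lem:avg}
Let $B\subset\R^6$ be bounded. For $r\le r'$ and $|u-u'|\le\tau$,
\begin{equation}\label{eq:two}
\big|\{z\in B:|\bar X_{s,u}z-Y_u|\le r,\ |\bar X_{s,u'}z-Y_{u'}|\le r'\}\big|\le Cr^3\Big(1\wedge\frac{r'}{|u-u'|}\Big)^3 .
\end{equation}
Moreover, with constants independent of $Y$ and $I$,
\begin{equation}\label{eq:avg}
\int_BN_r^2\le\frac{Ch^2}{h\vee r},\qquad\int_B\Big(\sum_{r\in\cR_n}N_r\Big)^2\le Ch\log(n+1),\qquad\int_B\Big(\sum_{r\in\cR_n}N_r\Big)^3\le Cn^{1/2}.
\end{equation}
\end{lem}

\begin{proof}
Consider two characteristics that have the same position at time $u$ and relative velocity $w$. Their difference $y$ satisfies $|\ddot y|\le\tau^{-2}|y|$. Hence, for $|u'-u|\le\tau$,
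\[
|y_{u'}-(u'-u)w|\le(\sinh1-1)|u'-u||w|\le\tfrac12|u'-u||w| .
\]
Now change variables to $(x,v)=\Phi_{s,u}z$. On the set in \eqref{eq:two}, $x$ lies in a ball of radius $r$. Given $x$, the velocity is bounded and lies in a set of diameter at most $4r'/|u-u'|$. This proves \eqref{eq:two}.

To prove \eqref{eq:avg} we may assume $h\le\tau$, by splitting $I$ into a bounded number of equal pieces. Integrating \eqref{eq:two} in $u,u'$ gives
\[
\int_BN_rN_{r'}\le Chr(r')^{-2}(h\wedge r')\le Ch\,r/r',\qquad r\le r' .
\]
The first two bounds follow. For the third, order the three times and apply \eqref{eq:two} to the first and the last:
\[
\int_BN_r^3\le Cr^{-3}\int_0^\infty u\,(1\wedge r/u)^3\md u\le C/r .
\]
Then sum the $L^3$ norms over $r$.
\end{proof}

\section{Proof of Theorem \ref{thm:L1}}\label{sec:4}

Write $F^n_t=K*\mu^n_t$. Suppose the first $n$ particles have been constructed. Their positions are Lipschitz in time, so Lemma~\ref{lem:test}, applied conditionally on $\cF_n$ with $G=F^n$ and $R=R_{n+1}$, constructs the next one. Let $g^{n+1}_t$ be the corresponding density. Since $\bP(\zeta_{n+1}\le t\,|\cF_n)=\int(f_t-g^{n+1}_t)$, we have
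\begin{equation}\label{eq:frozen}
\bP(\zeta_{n+1}\le t\,|\cF_n)\le\|g^{n+1}_t-f_t\|,\qquad\|\nu^{n+1}_t-f_t\|\le2\|g^{n+1}_t-f_t\| .
\end{equation}

Fix a smooth radial function $\kappa$ with values in $[0,1]$, equal to $1$ on the ball of radius $1/2$ and to $0$ outside the unit ball. Take $\varphi=f\kappa_R$ in \eqref{eq:stab}, where $\kappa_R(v)=\kappa(v/R)$. Then
\[
\cA\varphi=\kappa_R(F^n-F)\cdot\nabla_vf+fF^n\cdot\nabla\kappa_R-\sigma^2\nabla_vf\cdot\nabla\kappa_R-\tfrac{\sigma^2}2f\Delta\kappa_R .
\]
Assumptions \ref{as:K} and \ref{as:f} give
\begin{equation}\label{eq:Kint}
\sup_{t\le T}\sup_y\int(\rho_t+\psi_t)(x)\,|K(x-y)|\md x\le C .
\end{equation}
So the last three terms of $\cA\varphi$ have $L^1$ norm at most $C/R$. The same is true of $f_t-\varphi_t$, by the moment bound. Hence
\begin{equation}\label{eq:en}
e_{n+1}(t)\le\frac C{n+1}+2\int_0^t\E\int\psi_s|F^n_s-F_s|\md x\md s .
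\end{equation}

For a kernel $k$ define
\[
M[k](s,x)=\cK_n\big(k(x-X^i_s)-\E_{i-1}k(x-X^i_s)\big).
\]
Then
\begin{equation}\label{eq:split}
F^n_s-F_s=M[K](s,\cdot)+\cK_n\big(K*(\nu^i_s-f_s)\big).
\end{equation}
Let $K=K_1+K_2+K_3$ and $k=K_2+K_3$. We have $\int\psi_s|M[K_1]|\le2\|\psi_s\|_{L^\infty}\|K_1\|_{L^1}$. The summands of $M[k]$ are martingale differences, so
\[
\E\int\psi_s|M[k]|^2\md x\le\theta_n\sup_y\int\psi_s(x)|k(x-y)|^2\md x\le C\theta_n(\|K_2\|_{L^2}+\|K_3\|_{L^\infty})^2 .
\]
Therefore $\E\int\psi_s|M[K]|\le C\omega(\theta_n)$. We bound the last term of \eqref{eq:split} by \eqref{eq:Kint} and obtain
\[
e_{n+1}(t)\le\frac C{n+1}+C\omega(\theta_n)+C\int_0^t\cK_n(e_i(s))\md s .
\]

In case (1), $\theta_n\le\cK_n(\alpha_i)\to0$, and Lemma~\ref{lem:rec}(2) applies. In case (2), the definition of $\omega$ gives
\[
n^{-1/2}\le\omega(1/n)\le(N/n)^{1/2}\omega(1/N),\qquad n\le N,
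\]
and Lemma~\ref{lem:rec}(3) yields $e_N(t)\le C\omega(1/N)$.

Finally consider the Riesz forces with $R_n=\infty$. By induction and Lemma~\ref{lem:global}, the particles almost surely follow $C^2$ curves that never meet, and the flow of $F^n$ is defined almost everywhere in both time directions. Integrating along backward trajectories gives \eqref{eq:stab} with $\varphi=f$. So \eqref{eq:en} holds, and the rest of the proof is unchanged.\qed

\section{Proof of Theorem \ref{thm:VP}}\label{sec:5}

Fix $n\ge1$ and $t\in(0,T]$; constants will be uniform in both. Let $S=\operatorname{supp}f_0$. For $z\in S$ let $Z_s=(X_s,V_s)$ be the trajectory starting from $z$ in the field $F^n$, and let $\bar Z_s=(\bar X_s,\bar V_s)=\Phi_{0,s}z$. The maps $z\mapsto Z_s$ are $\cF_n$-measurable, defined almost everywhere, injective and measure preserving. Evaluating them at $Z^{n+1}_0$ gives $Z^{n+1}_s$. The density of $\nu^{n+1}_t$ at the point $Z_t$ is $f_0(z)=f_t(\bar Z_t)$, so
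\begin{equation}\label{eq:TV}
\|\nu^{n+1}_t-f_t\|=2\int_S\big(f_t(\bar Z_t)-f_t(Z_t)\big)_+\md z\le C\int_S\big(|Z_t-\bar Z_t|\wedge1\big)\md z .
\end{equation}

The points $\Phi_{s,u}z'$ with $s,u\in[0,T]$ and $\operatorname{dist}(z',\Phi_{0,s}S)\le1$ form a bounded set. Let $\chi\in C_c^\infty(\R^6)$ equal $1$ on this set, and let $Q\subset\R^3$ be a ball containing its projection onto positions. With $\kappa$ as in Section~\ref{sec:4}, put
\[
K_r(x)=K(x)\big(\kappa(x/r)-\kappa(2x/r)\big),\qquad K^\flat=\sum_{r\in\cR_n}K_r,\qquad M=M[K^\flat].
\]
Then
\begin{equation}\label{eq:Kr}
|K_r(x)|+r|\nabla K_r(x)|\le Cr^{-2}\one_{\{|x|\le r\}} .
\end{equation}
Also $\|K^\flat\|_{L^2}^2\le Cn^{1/2}$, and $K-K^\flat$ is the sum of a fixed bounded kernel and a kernel of $L^1$ norm at most $Cn^{-1/2}$. Define
\[
b_i(s)=\E\|K*(\nu^i_s-f_s)\|_{L^1(Q)}\le Ce_i(s),\qquad\beta_n(t)=\int_0^t\cK_n(b_i(s))\md s,
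\]
and $H=F^n-F-M$. By \eqref{eq:split} and the martingale estimates that follow it,
\begin{equation}\label{eq:H}
\E\int_0^t\!\!\int_Q\big(|H|+|M|^2\big)\md x\md s\le Cn^{-1/2}+\beta_n(t).
\end{equation}

\subsection{The upper bound}\leavevmode

\emph{Step 1: localization.} Let $\eps\in(0,1]$. If $|Z_s-\bar Z_s|$ first reaches $\eps$ at a time $s_0\le t$, Gronwall's inequality gives $\int_0^{s_0}|H+M|(s,X_s)\md s\ge c\eps$. It follows that $\int_0^{s_0}(|H|+|M|^2)(s,X_s)\md s\ge c\eps^2$. Up to time $s_0$ the position lies in $Q$ and the velocity is bounded. So measure preservation and \eqref{eq:H} yield
\begin{equation}\label{eq:exit}
\E\Big|\Big\{z\in S:\sup_{s\le t}|Z_s-\bar Z_s|>\eps\Big\}\Big|\le C\eps^{-2}\big(n^{-1/2}+\beta_n(t)\big).
\end{equation}
We write
\[
S_t=\Big\{z\in S:\sup_{s\le t}|Z_s-\bar Z_s|\le1\Big\},\qquad\nm{\phi}=\E\int_{S_t}|\phi|\md z .
\]

\emph{Step 2: a dyadic expansion.} Let $\cD_j$ be the partition of $[0,t]$ into $2^j$ equal intervals. For $I=[s,s']$ define
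\begin{gather*}
D_I=\int_I(F^n-F)(u,X_u)\md u,\qquad L_I(z')=\int_IM(u,\bar X_{s,u}z')\md u,\\
\eta_I=|V_{s'}-\bar V_{s,s'}Z_s|+|I|^{-1}|X_{s'}-\bar X_{s,s'}Z_s| .
\end{gather*}
The quantity to be estimated is
\[
a_*=\sup_{j\ge0}2^{j/2}a_j,\qquad a_j=2^{-j}\sum_{I\in\cD_j}\nm{D_I}.
\]
It is finite, because $2^ja_j\le C\,\E\int_0^t\int_Q|F^n-F|\le C$.

Gronwall's inequality, applied to $X_u-\bar X_{s,u}Z_s$, gives
\[
\eta_I\le|D_I|+\frac C{|I|}\int_I|D_{[s,u]}|\md u .
\]
Let $I\in\cD_j$. By binary expansion, $[s,u]$ is, up to endpoints, a union of dyadic intervals, at most one from each $\cD_l$ with $l>j$. A given interval of $\cD_l$ occurs for a fraction at most $2^{j-l}$ of the points $u\in I$. Hence
\begin{equation}\label{eq:eta}
2^{-j}\sum_{I\in\cD_j}\nm{\eta_I}\le C\sum_{l\ge j}a_l\le Ca_*2^{-j/2}.
\end{equation}

For a dyadic interval $I$ with halves $I^-=[s,m]$ and $I^+=[m,s']$, put
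\[
\Delta_I=L_{I^-}(Z_s)+L_{I^+}(Z_m)-L_I(Z_s)=L_{I^+}(Z_m)-L_{I^+}(\Phi_{s,m}Z_s).
\]
For fixed $n$ the field $M$ is Lipschitz in $x$, and $|X_u-\bar X_{s,u}Z_s|\le C(u-s)$ on $S_t$. So the sums of $L_{[u,u']}(Z_u)$ over finer and finer dyadic partitions of $I$ converge to $\int_IM(u,X_u)\md u$. Telescoping, we get on $S_t$
\begin{equation}\label{eq:sew}
D_I=L_I(Z_s)+\int_IH(u,X_u)\md u+\sum_{I'\subset I\text{ dyadic}}\Delta_{I'} .
\end{equation}
At a deterministic point, $L_I$ is an average of $n$ martingale differences. We use \eqref{eq:Kr} and apply \eqref{eq:avg} to each path $Y=X^i$. Together with measure preservation, this gives
\begin{equation}\label{eq:L}
\nm{L_I(Z_s)}^2\le C\,\E\|\chi L_I\|_{L^2}^2\le C|I|\delta_n^2 .
\end{equation}

\emph{Step 3: the remainder.} We claim that
\begin{equation}\label{eq:Delta}
\nm{\Delta_I}\le C|I|\,n^{-1/4}\nm{\eta_{I^-}}^{1/2}.
\end{equation}
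Let $L^r$ and $\Delta^r$ be defined with $K_r$ in place of $K^\flat$. Put $h=|I^+|$, $\ell=h\vee r$ and $\varphi=\chi L^r_{I^+}$. For $u\in I^+$ we have $|\nabla_x\bar X_{m,u}|\le C$ and $|\nabla_v\bar X_{m,u}|\le Ch$. So by \eqref{eq:Kr}, each of $\varphi$, $r\nabla_x\varphi$ and $(r/\ell)\nabla_v\varphi$ is an average of $n$ martingale differences whose uncentered terms are bounded by $CN_r\one_{\operatorname{supp}\chi}$. The first bound in \eqref{eq:avg} gives
\[
\E\Big(\|\varphi\|_{L^2}^2+r^2\|\nabla_x\varphi\|_{L^2}^2+\frac{r^2}{\ell^2}\|\nabla_v\varphi\|_{L^2}^2\Big)\le\frac{Ch^2}{n\ell}.
\]
Recall that the Hardy--Littlewood maximal operator $\mathcal M$ is bounded on $L^2$, and that every $C^1$ function satisfies
\[
|\varphi(z')-\varphi(z'')|\le C|z'-z''|\big(\mathcal M|\nabla\varphi|(z')+\mathcal M|\nabla\varphi|(z'')\big).
\]
We use these facts in the coordinates $(x,\ell v)$ and put $\Gamma=|\varphi|+Cr\mathcal M|\nabla\varphi|$. In the original coordinates, $\E\|\Gamma\|_{L^2}^2\le Ch^2/(n\ell)$. In the new ones, the distance between $Z_m$ and $\Phi_{s,m}Z_s$ is at most $\ell\eta_{I^-}$. Therefore, on $S_t$,
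\[
|\Delta^r_I|\le\big(\Gamma(Z_m)+\Gamma(\Phi_{s,m}Z_s)\big)\Big(1\wedge\frac{\ell\eta_{I^-}}r\Big).
\]
The function $\Gamma$ and the trajectory are dependent. However, for every realization both $z\mapsto Z_m$ and $z\mapsto\Phi_{s,m}Z_s$ preserve measure. By the Cauchy--Schwarz inequality and $(1\wedge x)^2\le x$,
\[
\nm{\Delta^r_I}\le\frac{Ch}{\sqrt{n\ell}}\Big(\frac{\ell\nm{\eta_{I^-}}}r\Big)^{1/2}=\frac{Ch}{\sqrt{nr}}\nm{\eta_{I^-}}^{1/2}.
\]
Summing over $r\in\cR_n$ proves \eqref{eq:Delta}.

\emph{Step 4: closing the estimate.} By \eqref{eq:Delta}, Jensen's inequality and \eqref{eq:eta},
\begin{equation}\label{eq:rem}
\sum_{j\ge0}\sum_{I\in\cD_j}\nm{\Delta_I}\le Cn^{-1/4}\sum_{j\ge0}(a_*2^{-j/2})^{1/2}\le Cn^{-1/4}a_*^{1/2}.
\end{equation}
Inserting \eqref{eq:H}, \eqref{eq:L} and \eqref{eq:rem} into \eqref{eq:sew} gives
\[
a_*\le C\big(\delta_n+\beta_n(t)+n^{-1/4}a_*^{1/2}\big),\qquad\text{and so}\qquad a_*\le C(\delta_n+\beta_n(t)).
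\]
By \eqref{eq:eta} with $j=0$ and \eqref{eq:exit} with $\eps=1$,
\begin{equation}\label{eq:dev}
\E\int_S\big(|Z_t-\bar Z_t|\wedge1\big)\md z\le C(\delta_n+\beta_n(t)).
\end{equation}
With \eqref{eq:TV} this yields $e_{n+1}(t)\le C\delta_{n+1}+C\int_0^t\cK_n(e_i(s))\md s$. Since $\delta_n\le\delta_N(N/n)^{1/2}$ for $n\le N$, Lemma~\ref{lem:rec}(3) gives $e_n\le C\delta_n$. As $\cK_n(\delta_i)\le2\delta_n$, we also get $\beta_n+a_*\le C\delta_n$. Part (1) now follows from \eqref{eq:dev}, because $f_0$ is bounded.

\subsection{The central limit theorem}\leavevmode

\emph{Step 5: linearization.} Let $\Xi_s(z)=\int_0^sJ_{u,s}(z)M(u,\bar X_u)\md u$. Its components solve
\[
\Xi^x_s=\int_0^s\Xi^v_u\md u,\qquad\Xi^v_s=L_{[0,s]}(z)+\int_0^s\nabla F(u,\bar X_u)\Xi^x_u\md u,
\]
so $\E\int_S|\Xi_s|^2\le C\delta_n^2$ by \eqref{eq:L}. For $s\le t$, apply \eqref{eq:sew} and \eqref{eq:rem} with $s$ in place of $t$. Since $S_t\subset S_s$ and $n^{-1/4}\delta_n^{1/2}=o(\delta_n)$, we obtain
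\[
\nm{D_{[0,s]}-L_{[0,s]}(z)}\le C\beta_n(t)+o(\delta_n)
\]
uniformly in $s$. The matrix $\nabla F=K*\nabla\rho$ is bounded and $\frac12$-H\"older in $x$, because $\nabla\rho$ is bounded with compact support. Thus
\[
|F(u,X_u)-F(u,\bar X_u)-\nabla F(u,\bar X_u)\Xi^x_u|\le C|X_u-\bar X_u-\Xi^x_u|+C|\Xi_u|^{3/2}.
\]
Gronwall's inequality and \eqref{eq:exit} now give
\begin{equation}\label{eq:lin}
\E\int_S\big(|Z_t-\bar Z_t-\Xi_t|\wedge1\big)\md z\le C\beta_n(t)+o(\delta_n).
\end{equation}

\emph{Step 6: the bias is negligible.} Let $\beta(t)=\limsup_n\beta_n(t)/\delta_n$, a bounded nondecreasing function. We show that $\beta=0$. For $\eps\le1/2$ put $K^\eps=K(1-\kappa(\cdot/\eps))$. Then
\[
b_{n+1}(t)\le C\eps\delta_n+\E\Big\|\int_S\big[K^\eps(\cdot-X_t)-K^\eps(\cdot-\bar X_t)\big]f_0\md z\Big\|_{L^1(Q)} .
\]
The map $y\mapsto K^\eps(\cdot-y)\in L^1(Q)$ is bounded by $C$. Its first derivative is bounded by $C\log(1/\eps)$ and its second by some $C_\eps$. We replace $X_t$ by $\bar X_t+\Xi^x_t$ using \eqref{eq:lin}, and expand to first order in $\Xi_t^x$. The Taylor remainder contributes at most $C_\eps\delta_n^2$. For each $x$, the linear term
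\[
\int_S\nabla K^\eps(x-\bar X_t)\,\Xi^x_t\,f_0\md z
\]
is an average of $n$ martingale differences. They are bounded by $C_\eps$, because $\int_S|K^\flat(\bar X_u-y)|\md z\le C$ for all $y$. So this term contributes at most $C_\eps n^{-1/2}=o(\delta_n)$. Hence
\[
\limsup_nb_n(t)/\delta_n\le C\eps+C\log(1/\eps)\beta(t).
\]
Averaging over the index and using Fatou's lemma, we get
\[
\beta(t)\le C_0\int_0^t\big(\eps+\log(1/\eps)\beta(s)\big)\md s
\]
with $C_0$ independent of $\eps$. If $\beta(t_0)=0$, Gronwall's inequality gives $\beta(t)\le C_0T\eps^{1-C_0(t-t_0)}$ for $t\ge t_0$. Letting $\eps\to0$ shows that $\beta(t)=0$ for $t\le t_0+1/(2C_0)$. Starting from $t_0=0$, we conclude that $\beta=0$ on $[0,T]$.

\emph{Step 7: the covariance.} Let $t\le\tau$ and $J_u=J_{u,t}(z)$, which is bounded and Lipschitz in $u$. We have
\[
\Xi_t=\frac1n\sum_{i=1}^n(\xi_i-\E_{i-1}\xi_i),\qquad\xi_i=\int_0^tJ_uK^\flat(y_u)\md u,\qquad y_u=\bar X_u-X^i_u .
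\]
By \eqref{eq:avg}, for every realization,
\begin{equation}\label{eq:mom}
\int_S|\xi_i|^2\md z\le C\log(n+1),\qquad\int_S|\xi_i|^3\md z\le Cn^{1/2}.
\end{equation}
Write $\phi\approx\phi'$ if $\E\int_S|\phi-\phi'|\md z=o(\log n)$ as $i,n\to\infty$ with $i\le n$. Let $\Omega_i$ be the event that $\sup_{u\le t}|Z^i_u-\bar Z^i_u|\le i^{-1/8}$. By \eqref{eq:exit}, $\bP(\Omega_i)\to1$, so $\one_{\Omega_i^c}|\xi_i|^2\approx0$. On $\Omega_i$ the particle $Z^i$ stays in a fixed ball. Its conditional density is bounded by $\|f_0\|_{L^\infty}$. Hence $|\E_{i-1}\one_{\Omega_i}\xi_i|\le C$, and
\begin{equation}\label{eq:cov}
\operatorname{Cov}(\xi_i\,|\,\cF_{i-1})\approx\E_{i-1}[\one_{\Omega_i}\xi_i\otimes\xi_i].
\end{equation}

Put $\Theta(y,w)=\int_\R K^\flat(y)\otimes K^\flat(y+sw)\md s$. We claim that
\begin{equation}\label{eq:line}
\one_{\Omega_i}\xi_i\otimes\xi_i\approx\one_{\Omega_i}\int_0^tJ_u\Theta(\bar Z_u-Z^i_u)J_u^\intercal\md u .
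\end{equation}
Both sides are sums over $r,r'\in\cR_n$ of integrals in $u$ and $u'=u+s$. Estimate \eqref{eq:two} applies to the left side. It also applies to the right side, since it holds for straight lines at all times and $z\mapsto(y_u,\dot y_u)$ preserves measure. Fix $m\ge1$. On either side, the pairs with $r/r'\notin[1/m,m]$ and the times with $|u-u'|>m(r\vee r')$ then contribute at most $Cm^{-1}\log n$ in $L^1(S)$.

In the remaining terms $|u-u'|\le m^2r$. On $\Omega_i$ we have $|\dot y_{u'}-\dot y_u|\le2i^{-1/8}+C|u-u'|$, and so
\[
|y_{u'}-y_u-(u'-u)\dot y_u|\le C_mr(i^{-1/8}+r),\qquad|J_{u'}-J_u|\le C_mr .
\]
Using \eqref{eq:Kr} and $\int_S|K_r(y_u)|\md z\le Cr$, we see that each remaining pair $(r,r')$ produces an error of at most $C_m(i^{-1/8}+r)$. This includes the contribution of $u'\notin[0,t]$ on the right side, for which $u$ is within $m^2r$ of an endpoint. The total error is at most $Cm^{-1}\log n+C_m(i^{-1/8}\log n+1)$. Since $m$ is arbitrary, \eqref{eq:line} follows.

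Estimate \eqref{eq:two} for straight lines also shows that, over bounded sets,
\[
\iint|\Theta|\md y\md w\le C\log(n+1),\qquad\iint|y||\Theta|\md y\md w\le C .
\]
The measure $\bP(Z^i_u\in\cdot\,,\Omega_i\,|\cF_{i-1})$ is supported in a fixed ball. Its expected distance from $f_u$ in total variation is at most $e_i(u)+\bP(\Omega_i^c)$, which tends to zero. So \eqref{eq:cov} and \eqref{eq:line} give
\[
\operatorname{Cov}(\xi_i\,|\,\cF_{i-1})\approx\int_0^tJ_u(\Theta*f_u)(\bar Z_u)J_u^\intercal\md u,
\]
where the convolution is in phase space. As $f$ is Lipschitz,
\[
(\Theta*f_u)(x,v)=\int\Big(\int\Theta(y,w)\md y\Big)f_u(x,v-w)\md w+O(1).
\]
Decomposing $y$ along and across $w$ gives
\[
\int\Theta(y,w)\md y=\frac1{|w|}\int_{w^\perp}q(p)\otimes q(p)\md p,\qquad q(p)=\int_\R K^\flat\Big(p+s\frac w{|w|}\Big)\md s .
\]
Here $q(p)=\pm2p/|p|^2+O(1)$ for $n^{-1/2}\le|p|\le1$. For smaller $|p|$ we have $|q(p)|\le Cn^{1/2}$, and for larger $|p|$ we have $q(p)=0$. Thus
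\[
\int_{w^\perp}q\otimes q\md p=4\pi\,\Pi_w\int_{n^{-1/2}}^1\frac{\md r}r+O(1)=2\pi\,\Pi_w\log n+O(1).
\]
We have proved that $\operatorname{Cov}(\xi_i\,|\,\cF_{i-1})\approx\Sigma_t(z)\log n$.

\emph{Step 8: conclusion.} By Step 7 and \eqref{eq:mom}, in $L^1(\bP\otimes\md z|_S)$,
\[
\frac1{n\log n}\sum_{i\le n}\operatorname{Cov}(\xi_i\,|\,\cF_{i-1})\to\Sigma_t(z),\qquad\frac1{(n\log n)^{3/2}}\sum_{i\le n}|\xi_i|^3\to0 .
\]
Every subsequence has a further subsequence along which both limits hold in $L^1(\bP)$ for almost every $z$. A martingale array is asymptotically Gaussian if it satisfies Lyapunov's condition and its conditional covariance converges in probability to a constant \citep[Corollary 3.1]{HH}. So $\Xi_t(z)/\delta_n$ converges in law to $\mathcal N(0,\Sigma_t(z))$ for these $z$. Since $Z^{n+1}_0$ is independent of $\cF_n$, we may integrate against $f_0$. Together with \eqref{eq:lin} and Step 6, this proves part (2).

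For part (3), \eqref{eq:TV} and the boundedness of $f_0$ give
\[
e_n(t)\ge c\,\E\big(f_t(\bar Z^n_t)-f_t(Z^n_t)\big)_+ .
\]
By part (2) and Fatou's lemma, $\liminf e_n(t)/\delta_n\ge c\,\E(-\nabla f_t(\bar Z_t)\cdot\xi)_+$. Since $f_t\circ\Phi_{u,t}=f_u$, the centered variable $\nabla f_t(\bar Z_t)\cdot\xi$ has variance
\[
\int_0^t\!\!\int f\,(\nabla_vf)^\intercal A\,\nabla_vf\md z\md u .
\]
This is positive, because $A$ is positive definite wherever $f>0$. Hence the lower limit for $e_n$ is positive. In particular $\xi$ is not identically zero, which gives the lower bound for the trajectories.\qed

\section{Proof of Theorem \ref{thm:VM}}\label{sec:6}

\emph{Step 1: construction.} Suppose that $V^1,\dots,V^n$ are continuous and piecewise smooth, with finitely many pieces, each smooth up to its endpoints. Away from the world lines, $\sF^n$ is then smooth except for jumps across finitely many forward light cones, issued from the break points. On each side of a cone, the field $\sF[Z^i]$ that jumps there has a smooth local extension.

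Along any curve of speed less than one, every retarded time is strictly increasing. So the curve crosses each cone at most once, and in a known direction. It follows that the equation of the next particle is uniquely solvable, forward and backward, in the set $U$ where $|v|<R_{n+1}$ and $x$ is off the world lines. Its solutions are again piecewise smooth.

The solution maps $\Psi_{s,t}$ preserve measure. To see this, mollify $\ddot X^i$ in the second term of \eqref{eq:LW}. The resulting vector fields are locally Lipschitz in $U$ and divergence free. They are locally bounded, uniformly in the mollification, and converge locally uniformly off the cones. By compactness and uniqueness, their flows converge at each point where $\Psi_{s,t}$ is defined. Fatou's lemma gives $\int\phi\circ\Psi_{s,t}\le\int\phi$ for continuous $\phi\ge0$. The same holds for the inverse map, so measure is preserved.

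The proof of Lemma~\ref{lem:test} now applies with $\sigma=0$ and $\cA=\partial_t+\hat v\cdot\nabla_x+\mathsf L(v)\sF^n\cdot\nabla_v$. It constructs $Z^{n+1}$ and gives
\begin{equation}\label{eq:gb}
g^{n+1}_t\le\|f_0\|_{L^\infty}\one_{\{|v|<R_{n+1}\}} .
\end{equation}
Since speeds are less than one, we may enlarge $Q$ so that it contains all particles and the spatial support of $f$ up to time $T$. Put $Q_t=[0,t]\times Q$ and $u_n(t)=\E\int_{Q_t}|\sF^n-\sF|$. Choose $n_0$ with $R_{n_0}>P$. For $n\ge n_0$ we may take $\varphi=f$ in \eqref{eq:stab}, and \eqref{eq:frozen} yields
\begin{equation}\label{eq:eVM}
e_{n+1}(t)+\bP(\zeta_{n+1}\le t)\le3\,\E\|g^{n+1}_t-f_t\|\le Cu_n(t).
\end{equation}

\emph{Step 2: moments of the fields.} Fix $N$ and consider only indices up to $N$. The letter $\Lambda$ will denote quantities of the form $CR_N^m$, with $C$ and $m$ independent of $N$, and may change from line to line. Formula \eqref{eq:LW} can be written as
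\begin{equation}\label{eq:LW2}
(1-\bn\cdot\hat V_s)\,\sF[Z](s+|y|,X_s+y)=\frac{\mathsf a(\bn,V_s)}{|y|^2}+\frac{\mathsf b(\bn,V_s)\dot V_s}{|y|}.
\end{equation}
The coefficients $\mathsf a$, $\mathsf b$ and $(1-\bn\cdot\hat v)^{-1}$ are bounded by $\Lambda$ for $|v|\le R_N\vee P$. The change of variables $(s,y)\mapsto(s+|y|,X_s+y)$ is one-to-one, with Jacobian $1-\bn\cdot\hat V_s$. Points of $Q_t$ correspond to $-C\le s\le t$ and $|y|\le t-s$. The lower bound on $s$ holds because $|V_0|\le P$.

Choose $q\in(1,3/2)$ with $\gamma'=1-1/q>\gamma$. Then $|y|^{-2q}$ is locally integrable, and
\[
\int_{Q_t}|\sF[Z^{n+1}]|^q\le\Lambda+\Lambda\int_0^t(t-s)|\dot V^{n+1}_s|^q\md s .
\]
By \eqref{eq:gb}, $\E_n|\dot V^{n+1}_s|^q\le\Lambda\int_Q|\sF^n(s,x)|^q\md x$. Put $m_n(t)=\E\int_{Q_t}|\sF[Z^n]|^q$. Jensen's inequality gives $m_1\le\Lambda$ and
\[
m_{n+1}(t)\le\Lambda+\Lambda\int_0^t\cK_n(m_i(s))\md s .
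\]
So $m_n(T)\le\me^\Lambda$ by Lemma~\ref{lem:rec}(1). For $1<q\le2$, Burkholder's inequality implies $\E|\sum d_i|^q\le C\sum\E|d_i|^q$ for martingale differences $d_i$. We apply it at each point of $Q_T$ and use H\"older's inequality:
\begin{equation}\label{eq:mVM}
\E\int_{Q_T}\big|\cK_n\big(\sF[Z^i]-\E_{i-1}\sF[Z^i]\big)\big|\le\me^\Lambda n^{-\gamma'}.
\end{equation}

\emph{Step 3: the conditional means.} The field $\E\,\sF[\bar Z]$ solves Maxwell's equations with the charge and current of $f$. By \eqref{eq:LW2} it is a retarded integral of $f$ and of $\one_{\{s>0\}}f\,\mathsf L\sF$ against locally integrable kernels, as in the representation of \citet{GS}. In particular it is continuous. Uniqueness for the linear Maxwell equations gives $\sF=\sF^{\rm in}+\E\,\sF[\bar Z]$. So \eqref{eq:mVM} implies
\begin{equation}\label{eq:u}
u_n(t)\le\me^\Lambda n^{-\gamma'}+\cK_n(k_i(t)),\qquad k_i(t)=\E\int_{Q_t}\big|\E_{i-1}\sF[Z^i]-\E\,\sF[\bar Z]\big| .
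\end{equation}

Let $\phi$ be a measurable function supported in $Q_t$, with $|\phi|\le1$. By \eqref{eq:LW2},
\[
\int\sF[Z]\cdot\phi=\int_{-\infty}^t\int_{|y|\le t-s}\Big(\frac{\mathsf a(\bn,V_s)}{|y|^2}+\frac{\mathsf b(\bn,V_s)\dot V_s}{|y|}\Big)\cdot\phi(s+|y|,X_s+y)\md y\md s .
\]
We compare the conditional expectation of this expression for $Z^{n+1}$ with its expectation for $\bar Z$. The contributions of $s<0$ coincide, since the initial laws do. For $s>0$, the first term is an integral against $\nu^{n+1}_s-f_s$. The second is an integral against $g^{n+1}_s\mathsf L\sF^n-f_s\mathsf L\sF$, and by \eqref{eq:gb},
\[
\|g^{n+1}_s\mathsf L\sF^n-f_s\mathsf L\sF\|\le\Lambda\int_Q|\sF^n-\sF|(s,x)\md x+C\|g^{n+1}_s-f_s\| .
\]
The $y$-integrals of $|y|^{-2}$ and $|y|^{-1}$ are both at most $C(t-s)$. We take the supremum over $\phi$, then the expectation, and use \eqref{eq:eVM}. For $n\ge n_0$ this gives
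\[
k_{n+1}(t)\le\Lambda\int_0^t(t-s)\big(u_n(s)+u_n'(s)\big)\md s\le\Lambda\int_0^tu_n(s)\md s .
\]

For the indices $i\le n_0$, Step 2 gives $k_i\le\me^\Lambda$. With \eqref{eq:u} we conclude that, for all $n<N$,
\[
k_{n+1}(t)\le\me^\Lambda(n+1)^{-\gamma'}+\Lambda\int_0^t\cK_n(k_i(s))\md s .
\]
Since $\gamma'<1/2$, Lemma~\ref{lem:rec}(3) applies with $\eps=\me^\Lambda N^{-\gamma'}$. Then \eqref{eq:u} gives $u_N(T)\le\me^\Lambda N^{-\gamma'}$. Finally $\me^\Lambda=N^{o(1)}$, because $R_N=O(\log\log N)$. Hence $u_N(T)\le CN^{-\gamma}$, and \eqref{eq:eVM} completes the proof.\qed

\appendix
\section{Global trajectories for Riesz forces}\label{app}

\begin{lem}\label{lem:global}
Let $d=3$, $\sigma=0$ and $K(x)=\pm x/|x|^{\lambda+1}$ with $1<\lambda<3$. Let $Y^1,\dots,Y^m$ be $C^2$ curves on $[0,T]$ with pairwise distinct positions at all times. For any starting time and almost every starting point, the solution of \eqref{eq:test}, without any speed limit, exists on $[0,T]$ and never meets the curves.
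\end{lem}

\begin{proof}
Write $G=-\nabla_x\mathcal U$, where $\mathcal U(t,x)=\pm\sum_ic_i|x-Y^i_t|^{1-\lambda}/(\lambda-1)$. Choose $r_0\le1$ so small that the balls of radius $2r_0$ around the $Y^i_t$ are disjoint. Choose a compactly supported $C^1$ field $u(t,x)$ that equals $\dot Y^i_t$ on the ball $B^i_t$ of radius $r_0$ around $Y^i_t$. Along a trajectory, the energy $\mathcal E=\frac12|v-u|^2+\mathcal U$ satisfies
\[
\dot{\mathcal E}=(\partial_t+u\cdot\nabla_x)\mathcal U-(v-u)\cdot(\partial_t+v\cdot\nabla_x)u .
\]
The first term is bounded, since its singular part cancels in each ball. Put $p=|x-Y^i_t|^{-(\lambda-1)/2}$ on $B^i_t$, and $p=0$ outside the balls. Outside the balls, $|v|^2\le C(1+|\mathcal E|)$. Inside them, $\nabla_xu=0$ and $|v-u|\le C(|\mathcal E|^{1/2}+p)$. In both cases
\[
|\dot{\mathcal E}|\le C(1+|\mathcal E|)+Cp\,\one_{\{|\mathcal E|\le p\}} .
\]

For $x\in B^i_t$, the set $\{v:|\mathcal E|\le h\}$ is a spherical shell or a ball, of volume at most $Ch(h+p^2)^{1/2}$. Consequently
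\[
\int p\,\one_{\{|\mathcal E|\le p\}}\md v\le Cp^3,\qquad\int\frac{|v-u|}{|x-Y^i_t|}\one_{\{|\mathcal E|\le h\}}\md v\le C_h|x-Y^i_t|^{-\lambda}.
\]
Both bounds are integrable over $B^i_t$, because $\lambda<3$. The local flow preserves measure. So, for every integer $h$, both integrands are integrable in time along almost every maximal trajectory, over the times it spends in the balls.

The first of these facts and Gronwall's inequality show that $\mathcal E$ stays bounded. The second then shows that $\log(|X_t-Y^i_t|\wedge r_0)$ has finite variation. Hence the trajectory stays away from the curves, the force along it is bounded, and it exists on all of $[0,T]$.
\end{proof}

\end{document}
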